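\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{thmd}{Theorem~D}
\newtheorem*{thme}{Theorem~E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathbf{g}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\id}{id}

\title[Syzygies and homological dimensions]{$L_1$-syzygies and the homological dimensions of Banach spaces}
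\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hilbert space has infinite projective, flat and injective dimension in the category of Banach spaces, and that $\Ext^n(\ell_2,\ell_2)\neq0$ for every $n$. More generally, a space of finite flat dimension has cotype $2$ and satisfies Grothendieck's theorem, while an infinite-dimensional space of cotype $2$ has infinite injective dimension. Hence every infinite-dimensional Banach space has infinite projective or infinite injective dimension. The main tool is the construction of arbitrarily long exact sequences $0\to\ell_2\to L_1\to\cdots\to L_1$. We also show that each of the three dimensions takes every finite value.
\end{abstract}

\maketitle

\section{Introduction}

The homological dimensions of a Banach space record how long its resolutions have to be. Their study was begun by Wodzicki \cite{Wo}, and they have remained unknown for most classical spaces, Hilbert space included. Here we construct arbitrarily long exact sequences of $L_1$-spaces starting from $\ell_2$, and we use them to compute these dimensions.

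We first recall the definitions; our reference is \cite{CCG}. The \emph{projective dimension} $\pd(X)$ is the least $n$ for which there is an exact sequence
\[
0\to P_n\to\cdots\to P_0\to X\to0
\]
with each $P_k$ projective, that is, isomorphic to some $\ell_1(\Gamma)$. If the $P_k$ are only required to be $\mathcal L_1$-spaces, that is, to have injective duals, we obtain the \emph{flat dimension} $\fd(X)$. The \emph{injective dimension} $\id(X)$ is the least $n$ for which there is an exact sequence $0\to X\to I_0\to\cdots\to I_n\to0$ with each $I_k$ injective. In each case the dimension is $\infty$ if there is no such $n$.

Bourgain's uncomplemented copy of $\ell_1$ in $\ell_1$ \cite{Bo} gives a space of projective dimension $1$, and Kadets's universal space has infinite projective and injective dimension \cite{CCG}. For the classical spaces, most of what is known consists of small lower bounds. Kalton and Pe\l czy\'nski \cite{KPe} showed that $\fd(X)\geq2$ if $X$ contains the spaces $\ell_\infty^N$ uniformly. Cabello S\'anchez, Castillo, Corr\^ea, Ferenczi and Garc\'ia \cite{Ext2} proved that $\Ext^2(\ell_2,\ell_2)\ne0$, so the three dimensions of $\ell_2$ are at least $2$. To compute them is Problem~1 of \cite{CCG}. Recently, Lambie-Hanson and Schrittesser \cite{LS} proved that $\id(c_0)\geq3$ under the Continuum Hypothesis, and drew attention to how few injective dimensions are known. Their paper was our starting point. Our first theorem solves the problem for $\ell_2$ and for many other spaces.

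\begin{thma}
\begin{enumerate}
\item If $X$ is infinite-dimensional and has nontrivial type, then $\pd(X)=\fd(X)=\id(X)=\infty$. This applies to $\ell_p$ and $L_p$ for $1<p<\infty$.
\item $\id(\ell_1)=\id(L_1)=\infty$.
\item If $X$ is $c_0$ or an infinite-dimensional $C(K)$, then $\pd(X)=\fd(X)=\infty$.
\end{enumerate}
\end{thma}

Theorem A follows from restrictions that apply to all Banach spaces. Recall that $X$ \emph{satisfies Grothendieck's theorem} if every operator $X\to\ell_2$ is $1$-summing.

\begin{thmb}
Let $X$ be a Banach space.
\begin{enumerate}
\item If $\fd(X)<\infty$, then $X$ has cotype $2$ and satisfies Grothendieck's theorem.
\item If $X$ is infinite-dimensional and has cotype $2$, then $\id(X)=\infty$.
\end{enumerate}
Thus, if $X$ is infinite-dimensional, then $\pd(X)=\fd(X)=\infty$ or $\id(X)=\infty$.
\end{thmb}

Our lower bounds for $\id(X)$ pass through $X^{**}$, so they say nothing about $\id(c_0)$. Among infinite-dimensional spaces with an unconditional basis, $c_0$ is the only one that escapes them (Corollary~\ref{cor:lattice}).

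The source of Theorem B is the following construction. Let $\gamma$ be the standard Gaussian measure on $\R^\N$, and let $\g:\ell_2\to L_1(\gamma)$ send the unit vectors to the coordinate functions $g_i$.

\begin{thmc}
For every $n\geq1$ there is an exact sequence of Banach spaces
\[
0\to\ell_2\xrightarrow{\ j\ }\underbrace{L_1\to L_1\to\cdots\to L_1}_{n\text{ terms}}\to Y\to0
\]
in which $j$ factors through $\g$.
\end{thmc}

The closest earlier result is Nasseri's recent theorem \cite{Na} that the quotient of $L_1$ by the span of the Rademacher functions embeds in $L_1$. This is the Rademacher counterpart of the case $n=2$.

Finite dimensions do occur, and cotype $2$ is the exact threshold in Theorem B(2).

\begin{thmd}
\begin{enumerate}
\item For every $n$ there is a separable Banach space $X$ with $\pd(X)=\fd(X)=\id(X^*)=n$.
\item For every $q>2$ there is a Banach space of cotype $q$ whose injective dimension is $1$.
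\end{enumerate}
\end{thmd}

We know of no earlier example of a finite dimension greater than $1$. Part (2) also shows that Rosenthal's theorem that infinite-dimensional injective spaces contain $\ell_\infty$ \cite{Ro} does not extend to injective dimension $1$. Finally, a separate argument extends the main result of \cite{Ext2} to all degrees.

\begin{thme}
$\Ext^n(\ell_2,\ell_2)\neq0$ for every $n\geq1$.
\end{thme}

In Section~\ref{sec:syz} we introduce $L_1$-syzygies and derive Theorem B from Theorem C. In Section~\ref{sec:gauss} we prove Theorem C and then Theorem A. Theorems D and E are proved in Sections~\ref{sec:finite} and~\ref{sec:ext}, and Section~\ref{sec:q} lists some questions.

\subsection{Notation}
Banach spaces are real, operators are bounded, and $L_1=L_1[0,1]$. Direct sums are $\ell_1$-sums unless we say otherwise, and $[m]=\{1,\dots,m\}$. For type, cotype, summing operators, Dvoretzky's theorem and local reflexivity, see \cite{DJT}.

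The group $\Ext^n(X,Y)$ can be computed from a projective resolution of $X$, from an injective resolution of $Y$, or from exact sequences of length $n$, and the usual long exact sequences are available \cite{CCG}. We have $\id(X)\le n$ if and only if $\Ext^{n+1}(\cdot,X)=0$, and then all higher groups vanish too. The dual of a projective resolution of $X$ is an injective resolution of $X^*$. Hence $\Ext^n(X,Y^*)\cong\Ext^n(Y,X^*)$, and in particular
\begin{equation}\label{eq:lift}
\Ext^n(L_1(\mu),Y^*)=0\qquad(n\geq1).
\end{equation}
For the same reason, and because the bidual of an injective space is injective,
\begin{equation}\label{eq:dims}
\id(X^*)=\fd(X)\leq\pd(X),\qquad \fd(X^*)=\id(X^{**})\leq\id(X).
\end{equation}

\section{$L_1$-syzygies}\label{sec:syz}

In a resolution of $W$, the space $W$ stands at the right end of an exact sequence of $L_1$-spaces. We shall place it at the left end.

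\begin{definition}
A Banach space $W$ is an \emph{$L_1$-syzygy of order $n$} if there is an exact sequence
\[
0\to W\xrightarrow{\ j\ }L^1\to\cdots\to L^n\to Y\to0
\]
in which each $L^k$ is a space $L_1(\mu_k)$. We then say that $j$ is a \emph{witness}.
\end{definition}

\begin{example}
Up to isomorphism, the syzygies of order $1$ are the subspaces of $L_1$-spaces. Those of order $2$ are the kernels of operators with closed range between $L_1$-spaces.
\end{example}

\begin{proposition}\label{prop:shift}
Let $W$ be an $L_1$-syzygy of order $n$ with witness $j$, and let $Z$ be a dual space with $\id(Z)<n$. Then $\Ext^1(W,Z)=0$, and every operator $W\to Z$ extends along $j$.
\end{proposition}

\begin{proof}
Split the sequence into short exact sequences $0\to W_{k-1}\to L^k\to W_k\to0$, with $W_0=W$ and $W_n=Y$. By \eqref{eq:lift}, $\Ext^r(W_{k-1},Z)\cong\Ext^{r+1}(W_k,Z)$ for $r\geq1$. Thus $\Ext^1(W,Z)\cong\Ext^{n+1}(Y,Z)=0$ and $\Ext^1(W_1,Z)\cong\Ext^n(Y,Z)=0$. The latter gives the extension property.
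\end{proof}

We also need the twisted Hilbert spaces of Kalton and Peck \cite{KP}. Let $\mathcal H$ be a Hilbert space. For $x=(x_i)\in\ell_2^N(\mathcal H)$ put $\Omega x=(x_i\log(\|x\|/\|x_i\|))_i$, with entry $0$ where $x_i=0$. Let $Z^N(\mathcal H)$ be the space of pairs of elements of $\ell_2^N(\mathcal H)$, with
\[
\|(y,x)\|=\inf\Big\{\Big\|y-\sum_r\Omega x^r\Big\|+\sum_r\|x^r\| : x=\sum_rx^r\text{ (a finite sum)}\Big\}.
\]

\begin{lemma}\label{lem:kp}
The map $\iota y=(y,0)$ is an isometric embedding into $Z^N(\mathcal H)$, the map $\pi(y,x)=x$ is a metric surjection with kernel the range of $\iota$, and $\|(\Omega x,x)\|=\|x\|$.
\end{lemma}

\begin{proof}
The inequality $st|\log(s/t)|\leq(s^2+t^2)/2$ gives $|\langle\Omega x,y\rangle-\langle x,\Omega y\rangle|\leq\|x\|\|y\|$, first for unit vectors and then by homogeneity in general. Summing, we find that $\|\sum_r\Omega x^r\|\leq\sum_r\|x^r\|$ whenever $\sum_rx^r=0$. Hence $\|(y,0)\|=\|y\|$. The rest follows from $\|(y,x)\|\geq\|x\|\geq\|(\Omega x,x)\|$.
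\end{proof}

We now prove Theorem B, taking Theorem C for granted. In part (1), the passage from the extension property to the conclusion is a known argument; compare \cite[Theorem 6.8]{Pi86}.

\begin{proof}[Proof of Theorem B]
(1) By \eqref{eq:dims}, $\id(X^*)<\infty$. By Theorem C and Proposition~\ref{prop:shift}, every operator $u:\ell_2\to X^*$ equals $U\g$ for some $U:L_1(\gamma)\to X^*$. By the open mapping theorem we can take $\|U\|\leq C\|u\|$ for a fixed $C$. Since $L_1(\gamma;X)$ is the projective tensor product of $L_1(\gamma)$ and $X$, for $x_1,\dots,x_N\in X$ we get
\[
\sum_i\langle ue_i,x_i\rangle=\sum_i\langle Ug_i,x_i\rangle\leq C\|u\|\,\E\Big\|\sum_ig_ix_i\Big\|.
\]
Take $ue_i=a_ix_i^*$, where $x_i^*$ is a unit functional norming $x_i$ and $\sum a_i^2=1$. Then $\|u\|\leq1$, and so $(\sum\|x_i\|^2)^{1/2}\leq C\,\E\|\sum g_ix_i\|$. This is Gaussian cotype $2$, which is equivalent to cotype $2$ \cite{MP}.

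Given $T:X\to\ell_2$, write $T^*=U\g$. Then $T=\g^*U^*|_X$. The operator $\g^*$ factors through the inclusion $L_\infty(\gamma)\to L_2(\gamma)$, so $T$ is $2$-summing. By a theorem of Maurey, every $2$-summing operator on a space of cotype $2$ is $1$-summing \cite[Chapter 11]{DJT}.

(2) Suppose that $X$ is infinite-dimensional and $\id(X)<\infty$. By \eqref{eq:dims}, Theorem C and Proposition~\ref{prop:shift}, $\Ext^1(\ell_2,X^{**})=0$. Apply this to the $\ell_2$-sum of the spaces $Z^N(\R)$. We obtain a $C$ such that, for all $N$, every $u:\ell_2^N\to X^{**}$ equals $U\iota$ for some $U:Z^N(\R)\to X^{**}$ with $\|U\|\leq C\|u\|$.

By Dvoretzky's theorem, choose $u:\ell_2^N\to X$ with $\|u\|\leq2$ and $\|ue_i\|\geq1$ for all $i$. Put $a=\log\sqrt N$ and $z_i=(ae_i,e_i)$. As $\Omega e_i=0$, we have $\|Uz_i\|\geq a-2C$. On the other hand, for $\varepsilon\in\{\pm1\}^N$ we have $\sum\varepsilon_iz_i=(\Omega\varepsilon,\varepsilon)$, so $\|\sum\varepsilon_iUz_i\|\leq2C\sqrt N$. Letting $N\to\infty$, we see that $X^{**}$ fails to have cotype $2$. By local reflexivity, so does $X$.
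\end{proof}

\begin{corollary}\label{cor:lattice}
A Banach lattice of finite flat dimension is order isomorphic to some $L_1(\mu)$. If $X$ is infinite-dimensional and has an unconditional basis, then $\fd(X)=\infty$ unless $X\cong\ell_1$, and $\id(X)=\infty$ unless $X\cong c_0$.
\end{corollary}

\begin{proof}
We use standard facts from \cite[Sections 1.b and 1.f]{LT}. Let $X$ be a Banach lattice with $\fd(X)<\infty$, and let $x_1,\dots,x_N\in X$ be disjoint. Choose disjoint unit functionals $x_i^*$ norming them. Since $X$ has cotype $2$, it has a lower $2$-estimate, so $X^*$ has an upper $2$-estimate. Hence the norm of $x\mapsto(x_i^*(x))_i\in\ell_2^N$ is bounded by a constant depending only on $X$. By Theorem B(1), so is its $1$-summing norm, and therefore
\[
\sum\|x_i\|\leq C\max_\pm\Big\|\sum\pm x_i\Big\|=C\Big\|\sum x_i\Big\|.
\]
A Banach lattice with such a lower $1$-estimate is order isomorphic to some $L_1(\mu)$.

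Now let $X$ have a normalized unconditional basis. If $\fd(X)<\infty$, the displayed estimate shows that the basis is equivalent to that of $\ell_1$. If $\id(X)<\infty$, then $\fd(X^*)<\infty$, so the biorthogonal functionals are equivalent to the basis of $\ell_1$, and $X\cong c_0$.
\end{proof}

\section{Hilbert space as an $L_1$-syzygy}\label{sec:gauss}

We shall obtain Theorem C from an estimate for a complex of functions of Gaussian vectors. Its first differential is a linearity test in the spirit of \cite{BLR}. Rescaling by a small $\rho$ multiplies linear cochains by $\rho$, and we show that, up to coboundaries, it shrinks all other cocycles faster. Comparing rates of rescaling is also the method used with the Breen--Deligne resolution in \cite[Lecture IV]{Sch}.

For a finite-dimensional Euclidean space $E$, let $\gamma_E$ be the standard Gaussian measure on $E^\N$, and put $\Phi(E)=L_1(\gamma_E)$. A contraction $A:E\to E'$ has a second quantization
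\[
\Gamma(A):\Phi(E)\to\Phi(E'),\qquad(\Gamma(A)f)(x)=\int f\big(A^*x+(1-A^*A)^{1/2}z\big)\,d\gamma_E(z),
\]
where matrices act coordinatewise. We use the following standard properties \cite[Chapter 4]{Ja}.
\begin{itemize}
\item $\Gamma(A)$ is a contraction, preserves odd functions, and $\Gamma(BA)=\Gamma(B)\Gamma(A)$.
\item If $A$ is an inclusion $E\subseteq E'$, then $\Gamma(A)$ is isometric. We use it to regard $\Phi(E)$ as a subspace of $\Phi(E')$.
\item The \emph{linear} functions $x\mapsto\sum_i\langle h_i,x_i\rangle$, $h\in\ell_2(E)$, form a closed subspace $\Lambda(E)\cong E\otimes\ell_2$ of $\Phi(E)$, on which $\Gamma(A)$ acts as $A\otimes1$.
\item $P_\rho:=\Gamma(\rho\cdot1)$ multiplies the $k$-th Wiener chaos in $L_2(\gamma_E)$ by $\rho^k$. The chaoses of order $0$ and $1$ span the \emph{affine} functions $\R+\Lambda(E)$.
\end{itemize}
Let $\Phi_{\mathrm{odd}}(E)$ be the subspace of odd functions. If $E\neq0$, restriction to a half-space shows that it is isometric to $L_1$.

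Fix $m\geq3$. For nonempty $I\subseteq[m]$, let $E_I$ be the space of vectors in $\R^m$ that are supported on $I$ and have coordinate sum $0$. Define a cochain complex $K$ by
\[
K^k=\bigoplus_{|I|=k+1}\Phi_{\mathrm{odd}}(E_I),\qquad(dF)_I=\sum_l(-1)^lF_{I\setminus\{i_l\}},
\]
where $I=\{i_0<i_1<\cdots\}$. We have $K^k=0$ for $k\leq0$. The spaces $\Lambda^k=\bigoplus_{|I|=k+1}\Lambda(E_I)$ form a closed subcomplex $\Lambda$. Let $Q=K/\Lambda$, with the quotient norms. The operator $P_\rho$ acts on all three complexes as a chain map.

\begin{theorem}\label{thm:main}
There is a constant $C\geq1$, depending only on $m$, with the following property. Let $\rho=N^{-3}$ for an integer $N\geq m$, let $k\leq m-2$, and let $F\in Q^k$. Then there is $G\in Q^{k-1}$ with
\[
\|G\|\leq C\|F\|,\qquad\|P_\rho F-dG\|\leq C\rho^{4/3}\|F\|+C\|dF\|.
\]
\end{theorem}

Before proving this estimate, we explain how it gives Theorem C.

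\begin{proof}[Proof of Theorem C]
Let $m=n+2$, and fix $\rho$ as in Theorem~\ref{thm:main} with $2C\rho^{1/3}\leq1/4$. For $V\in\{\Lambda,K,Q\}$ let $\widehat V=\ell_1(V)$, and define a chain map $A$ on $\widehat V$ by
\[
A(F_0,F_1,\dots)=2\rho^{-1}(P_\rho F_1,P_\rho F_2,\dots).
\]
Let $T(V)$ be the complex
\[
T(V)^k=\widehat V^k\oplus\widehat V^{k-1},\qquad\delta(F,G)=(dF,\,(1-A)F-dG).
\]
The sequence of complexes $0\to T(\Lambda)\to T(K)\to T(Q)\to0$ is exact. Cohomology below is algebraic: we do not take closures of ranges.

\begin{claim}\label{cl:lin}
$H^k(T(\Lambda))=0$ for $k\neq1$. The $1$-cocycles of $T(\Lambda)$ are the elements
\[
j(h)=\big(2^{-r}(e_b-e_a)\otimes h\big)_{r\geq0,\ a<b},\qquad h\in\ell_2.
\]
\end{claim}

\begin{proof}
On $\widehat\Lambda$ we have $((1-A)F)_r=F_r-2F_{r+1}$. This map is onto: given $G$, put $F_0=0$ and $F_{r+1}=(F_r-G_r)/2$. Its kernel consists of the sequences $(2^{-r}F)_r$ with $F\in\Lambda$. Hence $F\mapsto((2^{-r}F)_r,0)$ induces an isomorphism $H^*(\Lambda)\cong H^*(T(\Lambda))$.

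Now $\Lambda=\mathcal E\otimes\ell_2$, where $\mathcal E^k=\bigoplus_{|I|=k+1}E_I$ is finite-dimensional. Summing coordinates gives an exact sequence of complexes
\[
0\to\mathcal E\to\bigoplus_I\R^I\to\bigoplus_I\R\to0.
\]
The last term is the cochain complex of the simplex on $[m]$. The middle term is the sum over $c\in[m]$ of the cochain complexes of this simplex relative to the face opposite $c$, so it is acyclic. Thus $H^1(\mathcal E)=\R$, and the other groups vanish. As $\mathcal E^0=0$, the $1$-cocycles of $\mathcal E$ are the multiples of the cocycle $(e_b-e_a)_{a<b}$.
\end{proof}

\begin{claim}
$H^k(T(Q))=0$ for $k\leq n$.
\end{claim}

\begin{proof}
Put $B=1+2C/\rho$, so that $\|1-A\|\leq B$. Apply Theorem~\ref{thm:main} in each coordinate. For every $F\in\widehat Q^k$ with $k\leq n$, this gives $F^\flat\in\widehat Q^{k-1}$ with
\[
\|F^\flat\|\leq B\|F\|,\qquad\|AF-dF^\flat\|\leq\tfrac14\|F\|+B\|dF\|.
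\]
Let $(F,G)\in T(Q)^k$ be a cocycle. Then $dF=0$ and $dG=(1-A)F$, so $\|dG\|\leq B\|F\|$ and
\[
(F,G)-\delta(G+F^\flat,-G^\flat)=\big(AF-dF^\flat,\ AG-dG^\flat-(1-A)F^\flat\big).
\]
The components on the right have norms at most $\frac14\|F\|$ and $\frac14\|G\|+2B^2\|F\|$. In the equivalent norm $8B^2\|F\|+\|G\|$, the new cocycle is therefore at most half as large as the old one. Moreover, the norm of $(G+F^\flat,-G^\flat)$ is at most a fixed multiple of that of $(F,G)$. Iterating and summing a geometric series, we write $(F,G)$ as a coboundary.
\end{proof}

By the long exact sequence, $H^k(T(\Lambda))\to H^k(T(K))$ is an isomorphism for $k\leq n$. Since $T(K)^0=0$, Claim~\ref{cl:lin} shows that
\[
0\to\ell_2\xrightarrow{\ j\ }T(K)^1\to\cdots\to T(K)^n\to T(K)^n/\ker\delta\to0
\]
is exact. Each of $T(K)^1,\dots,T(K)^n$ is a countable $\ell_1$-sum of copies of $L_1$, hence isometric to $L_1$. Finally, identify $E_{\{a,b\}}$ with $\R$ by the unit vector $(e_b-e_a)/\sqrt2$. Then $j=\alpha\g$, where $\alpha f=(2^{-r}\sqrt2\,f_{\mathrm{odd}})_{r,\,a<b}$ and $f_{\mathrm{odd}}$ is the odd part of $f$.
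\end{proof}

The analytic content of Theorem~\ref{thm:main} is that a smoothed $L_1$-function is nearly affine near most points, with bounds that do not depend on the dimension. Let $N\geq m$ and put
\[
\rho=N^{-3},\qquad\theta=\frac1{mN^4},\qquad\mathcal T=\{0,\theta,\dots,(N^4-1)\theta\}.
\]
Then $\rho^2\leq\theta$, and $t+\theta\leq1/m$ for $t\in\mathcal T$. For $f\in\Phi(E)$, $t\in\mathcal T$ and $y\in E^\N$, let
\[
f_{t,y}(v)=\int f\big(\sqrt t\,y+\rho v+\sqrt{1-t-\rho^2}\,z\big)\,d\gamma_E(z).
\]

\begin{lemma}\label{lem:affine}
Let $f\in\Phi(E)$ and $\lambda\geq1$. Choose $t\in\mathcal T$ uniformly and, independently, $y$ with law $\gamma_E$. With probability at least $1-4/\lambda$, the distance in $\Phi(E)$ from $f_{t,y}$ to the affine functions is at most $\lambda^2(m+1)\rho^{4/3}\|f\|$.
\end{lemma}

\begin{proof}
By treating $f^+$ and $f^-$ separately, it suffices to prove the statement with $2/\lambda$ in place of $4/\lambda$ when $f\geq0$ and $\|f\|=1$. Let $(B_t)$ be a sequence of independent standard Brownian motions in $E$, with filtration $(\F_t)$. Put
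\[
M_t=\E[f(B_1)\mid\F_t],\qquad S_t=(\lambda-M_t)^+.
\]
Both are functions of $B_t$, and $S$ is a submartingale with values in $[0,\lambda]$.

Fix $t\in\mathcal T$ and condition on $\F_t$. Writing $B_t=\sqrt t\,y$ and $v=(B_{t+\rho^2}-B_t)/\rho$, we have $M_{t+\rho^2}=f_{t,y}(v)$. We compare this function of $v$ with
\[
Y=\E[\lambda-S_{t+\theta}\mid\F_{t+\rho^2}].
\]
Since $\lambda-S=\min(M,\lambda)$, we have $Y\leq M_{t+\rho^2}$. So on the event $\{M_t\leq\lambda\}$,
\[
\E\big[|M_{t+\rho^2}-Y|\bigm|\F_t\big]=M_t-\lambda+\E[S_{t+\theta}\mid\F_t]=a_t,
\]
where $a_t:=\E[S_{t+\theta}\mid\F_t]-S_t\geq0$.

Given $\F_t$, the variable $\lambda-S_{t+\theta}$ is a bounded function $\varphi$ of the standard Gaussian $(B_{t+\theta}-B_t)/\sqrt\theta$, and $Y=(P_r\varphi)(v)$ with $r^2=\rho^2/\theta=mN^{-2}$. By the chaos expansion, the $L_2$-distance from $P_r\varphi$ to the affine functions is at most $r^2\sqrt{b_t}$, where $b_t=\operatorname{Var}(S_{t+\theta}\mid\F_t)$. Thus, on $\{M_t\leq\lambda\}$, the distance in the statement is at most $a_t+r^2\sqrt{b_t}$.

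Because $S$ is a nonnegative submartingale,
\[
\E a_t=\E S_{t+\theta}-\E S_t,\qquad\E b_t\leq\E S_{t+\theta}^2-\E S_t^2.
\]
The right sides telescope, so their averages over $\mathcal T$ are at most $\lambda N^{-4}$ and $\lambda^2N^{-4}$. By Cauchy--Schwarz, the average over $t$ of $\E(a_t+r^2\sqrt{b_t})$ is at most
\[
\lambda N^{-4}+mN^{-2}\cdot\lambda N^{-2}=\lambda(m+1)\rho^{4/3}.
\]
By Markov's inequality, $a_t+r^2\sqrt{b_t}$ exceeds $\lambda$ times this number with probability at most $1/\lambda$. The event $\{M_t>\lambda\}$ also has probability at most $1/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $k\geq1$. The plan is to translate $F$, by a chain homotopy, to a point $y$ at which Lemma~\ref{lem:affine} applies. That point will depend on $F$.

Let $\Delta$ be the following simplicial complex. Its vertices are the triples $(c,i,\varepsilon)\in[m]\times[m]\times\{0,1\}$, and we call $c$ the \emph{color} of the vertex. Its simplices are the sets of vertices with distinct colors, oriented by increasing color. For nonempty $I\subseteq[m]$, let $\Delta_I$ be the subcomplex spanned by the vertices with $i\in I$. It is a join of $m$ nonempty discrete sets, so its reduced homology vanishes in degrees at most $m-2$. It contains the simplices $\sigma_I^\varepsilon=\{(i,i,\varepsilon):i\in I\}$.

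Put $\tau_\emptyset=0$. By induction on $|I|\leq m-1$, choose an integral $|I|$-chain $\tau_I$ in $\Delta_I$ with
\begin{equation}\label{eq:tau}
\partial\tau_I=\sigma_I^0-\sigma_I^1-\sum_l(-1)^l\tau_{I\setminus\{i_l\}}.
\end{equation}
This is possible because, by the inductive hypothesis, the right side is a reduced cycle of $\Delta_I$ of dimension $|I|-1\leq m-2$. Let $C_0$ be the sum of the absolute values of all coefficients of all the $\tau_I$. It depends only on $m$.

Now fix $t\in\mathcal T$, and give the vertex $(c,i,\varepsilon)$ the \emph{position} $(\rho e_i,\varepsilon\sqrt t\,e_i)\in\R^m\oplus\R^m$. Let $\sigma$ be a simplex with set of colors $J$ and positions $(p_c)_{c\in J}$. Define
\[
A_\sigma:E_J\to\R^m\oplus\R^m,\qquad A_\sigma a=\sum_{c\in J}a_cp_c.
\]
This is a contraction, since $\|p_c\|^2\leq\rho^2+t\leq1/m$. For $F\in K^{|J|-1}$ put $F[\sigma]=\Gamma(A_\sigma)F_J$, and extend this notation linearly to chains. Thus $F[\sigma]$ is a function of two variables $v,y\in(\R^m)^\N$. It has the following properties.
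\begin{enumerate}
\item[(a)] $\|F[\sigma]\|\leq\|F\|$, and $F[\sigma]$ is linear if $F\in\Lambda$.
\item[(b)] $(dF)[\sigma]=F[\partial\sigma]$, by the functoriality of $\Gamma$.
\item[(c)] If $\sigma\in\Delta_I$, then $A_\sigma$ takes values in $E_I\oplus\R^m$, because $\sum a_c=0$. Hence $F[\sigma](\cdot,y)\in\Phi(E_I)$ for almost every $y$.
\item[(d)] $F[\sigma_I^0](\cdot,y)=P_\rho F_I$ and $F[\sigma_I^1](\cdot,y)=(F_I)_{t,y_I}$, where $y_I$ is the coordinatewise orthogonal projection of $y$ to $E_I^\N$.
\end{enumerate}

Let $\bar F\in Q^k$ be given. Choose a representative $F\in K^k$ with $\|F\|\leq2\|\bar F\|$. Write $dF=F'+L$ with $L\in\Lambda^{k+1}$ and $\|F'\|\leq2\|d\bar F\|$. For $|I|=k+1$, equation \eqref{eq:tau} together with (b) and (d) gives
\begin{equation}\label{eq:homotopy}
P_\rho F_I-\sum_l(-1)^lF[\tau_{I\setminus\{i_l\}}]=F[\sigma_I^1]+F'[\tau_I]+L[\tau_I].
\end{equation}
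Put $\lambda=2^{m+4}$ and choose $(t,y)$ at random. Each of the following statements fails with probability at most $1/4$:
\begin{itemize}
\item for every $I$ of size $k+1$, the function $F[\sigma_I^1](\cdot,y)$ is within distance $\lambda^2(m+1)\rho^{4/3}\|F_I\|$ of the affine functions in $\Phi(E_I)$;
\item $\sum_{|I|=k}\|F[\tau_I](\cdot,y)\|\leq4C_0\|F\|$;
\item $\sum_{|I|=k+1}\|F'[\tau_I](\cdot,y)\|\leq4C_0\|F'\|$.
\end{itemize}
For the first, use (d), Lemma~\ref{lem:affine} and a union bound. For the other two, use (a) and Markov's inequality.

Fix $(t,y)$ for which all three hold. By avoiding a null set, we can also arrange that (c) and \eqref{eq:homotopy} hold at $y$ and that each $L[\tau_I](\cdot,y)$ is affine. For $|I|=k$, let $G_I$ be the odd part of $F[\tau_I](\cdot,y)$. Then $G\in K^{k-1}$ and $\|G\|\leq4C_0\|F\|$.

Finally, take odd parts in the variable $v$ in \eqref{eq:homotopy}. This operation is contractive and sends affine functions to linear ones. The left side becomes $(P_\rho F-dG)_I$, and we obtain
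\[
\operatorname{dist}(P_\rho F-dG,\Lambda^k)\leq\lambda^2(m+1)\rho^{4/3}\|F\|+4C_0\|F'\|.
\]
So the class of $G$ in $Q^{k-1}$ is as required.
\end{proof}

Theorems C and B are now established, and Theorem A follows.

\begin{proof}[Proof of Theorem A]
(1) By theorems of Pisier and of Figiel and Tomczak-Jaegermann, an infinite-dimensional space $X$ of nontrivial type contains uniformly complemented copies of the spaces $\ell_2^N$ \cite[Chapters 13 and 19]{DJT}. Hence so does $X^*$. The identity of $\ell_2^N$ has $1$-summing norm at least $\sqrt N$, so neither space satisfies Grothendieck's theorem. Now apply Theorem B(1) and \eqref{eq:dims}.

The spaces in (2) have cotype $2$, and those in (3) do not. So these parts follow from Theorem B(2) and B(1), respectively.
\end{proof}

\section{Spaces of finite homological dimension}\label{sec:finite}

For an operator $D$ between $\ell_1$-spaces and a Banach space $X$, write $D_X$ for the induced operator $D\otimes1$ between the corresponding spaces of $X$-valued sequences. The following lemma is a variant of Bourgain's example \cite{Bo}.

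\begin{lemma}\label{lem:D}
Let $V$ have cotype $2$ and let $2<q<\infty$. There is an operator $D:\ell_1\to\ell_1$ such that
\begin{enumerate}
\item $\|D_Vx\|\geq6\|x\|$ for all $x\in\ell_1(V)$;
\item $D_X$ is not bounded below if $X$ contains the spaces $\ell_s^N$ uniformly for some $s\in[q,\infty]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\ell_1^r$ and $B=L_1(\{\pm1\}^r)$, and define $S:A\to B$ by $Se_i=r^{1-1/q}\varepsilon_i$. By cotype $2$ and Cauchy--Schwarz, $\|S_Vx\|\geq c\,r^{1/2-1/q}\|x\|$ with $c>0$ independent of $r$. Fix $r$ such that this factor is at least $7$.

For $0\leq k\leq l$, let $U_{l,k}$ be the projective tensor product $B^{\otimes k}\otimes A^{\otimes(l-k)}$, which is a finite-dimensional $\ell_1$-space. Acting on factor number $k+1$, the operator $S$ maps $U_{l,k}$ to $U_{l,k+1}$. By Fubini's theorem it still expands $V$-valued vectors by a factor of at least $7$. Define
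\[
D:\bigoplus_{0\leq k<l}U_{l,k}\to\bigoplus_{1\leq k\leq l}U_{l,k},\qquad(Dx)_{l,k}=Sx_{l,k-1}-x_{l,k},
\]
where the sums run over both indices and $x_{l,l}=0$. Then (1) holds.

For (2), consider $a=r^{-1}\sum_ie_i\otimes e_i\in A\otimes\ell_s^r$ and $b=(S\otimes1)a$. Their norms are $1$ and $\beta=r^{1/s-1/q}\leq1$. Fix $l$, and let $x$ have the components $x_{l,k}=b^{\otimes k}\otimes a^{\otimes(l-k)}\in U_{l,k}\otimes\ell_s^{r^l}$ for $k<l$, and no others. Then $\|x\|=\sum_{k<l}\beta^k\geq l\beta^l$. The only nonzero component of $(D\otimes1)x$ is $b^{\otimes l}$, of norm $\beta^l$.
\end{proof}

\begin{proof}[Proof of Theorem D(1)]
For $n=0$ take $\ell_1$. For $n\geq1$ we construct exact sequences
\[
0\to P_n\xrightarrow{\ \partial\ }P_{n-1}\to\cdots\to P_0\to X_n\to0
\]
in which each $P_k$ is $\ell_1$ and $\partial_{c_0}$ is not bounded below. For $n=1$, use Lemma~\ref{lem:D} with $V=\R$ and $q=3$.

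Suppose that $X_n$ has been constructed. By Theorem B it has cotype $2$, so we may take $D$ as in Lemma~\ref{lem:D} for $V=X_n$ and $q=3$. Let $X_{n+1}$ be the cokernel of the embedding $D_{X_n}$. The complex $\ell_1(P_\bullet)$ resolves $\ell_1(X_n)$, and $D\otimes1$ is a chain map on it lifting $D_{X_n}$. Its mapping cone is a resolution of $X_{n+1}$ of length $n+1$ by copies of $\ell_1$, whose leftmost map is
\[
x\mapsto\big((D\otimes1)x,\,-(1\otimes\partial)x\big).
\]
Given $\varepsilon>0$, choose unit vectors $w,w'\in\ell_1(c_0)$ with $\|D_{c_0}w\|,\|\partial_{c_0}w'\|<\varepsilon$. Then $w\otimes w'$ is a unit vector with coefficients in $c_0(\N\times\N)$, and its image has norm less than $2\varepsilon$. This completes the construction.

Clearly $\pd(X_n)\leq n$. Suppose that $\id(X_n^*)<n$. The dual sequence is an injective resolution of $X_n^*$, so $\ker\partial^*$ is injective and $\partial^*$ has a bounded right inverse. Then every operator $c_0\to P_n^*$ lifts through $\partial^*$. This says that $(\partial_{c_0})^*$ is onto, so $\partial_{c_0}$ is bounded below, a contradiction. By \eqref{eq:dims}, all three dimensions equal $n$.
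\end{proof}

For the second part we iterate pushouts along operators of small norm, following the method of Pisier \cite{Pi83}. The property to be preserved comes from Lemma~\ref{lem:D}.

\begin{proof}[Proof of Theorem D(2)]
Take $D$ as in Lemma~\ref{lem:D} for $V=\ell_1$ and the given $q$. Call $X$ \emph{good} if $\|D_Xx\|\geq\|x\|$ for all $x$. By the Maurey--Pisier theorem \cite{MP}, an infinite-dimensional space contains the $\ell_s^N$ uniformly, where $s$ is the infimum of its cotypes. Hence good spaces have cotype $q$.

Call a pair $E\subseteq P$ \emph{admissible} if $P=\ell_1^N$ for some $N$, $E$ is a subspace, and $\|D_{P/E}x\|\geq3\|x\|$ for all $x$. Fix $\eta\in(0,1)$ with $3(1-\eta)-2\eta\|D\|\geq2$.

\begin{claim}
Every good $X$ embeds isometrically in a good $X'$ such that, for every admissible $E\subseteq P$, every operator $E\to X$ of norm at most $\eta$ extends to a contraction $P\to X'$.
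\end{claim}

\begin{proof}
Take the $\ell_1$-sum over all such pairs and operators. This gives a single pair $E\subseteq P$, with $D_{P/E}$ bounded below by $3$, and a single $u:E\to X$ with $\|u\|\leq\eta$. Put
\[
X'=(P\oplus X)/\{(e,-ue):e\in E\}.
\]
It contains $X$ isometrically, and the natural contraction $P\to X'$ extends $u$.

Represent $z\in\ell_1(X')$ by a pair $(p,x)$ with $\|p\|\leq2\|\bar p\|$, where $\bar p$ is the image of $p$ in $\ell_1(P/E)$. For $e\in\ell_1(E)$ we have $\|ue\|\leq\eta\|Dp+e\|+\eta\|Dp\|$, and so
\begin{align*}
\|Dp+e\|+\|Dx-ue\|&\geq(1-\eta)\|Dp+e\|-\eta\|Dp\|+\|x\|\\
&\geq\big(3(1-\eta)-2\eta\|D\|\big)\|\bar p\|+\|x\|\geq\|z\|.
\end{align*}
The infimum of the left side over $e$ is $\|D_{X'}z\|$.
\end{proof}

Start with $\ell_1$ and apply the claim $\omega_1$ times, taking completed unions at limit stages. We obtain an infinite-dimensional good space $X$ such that, for admissible $E\subseteq P$, every $u:E\to X$ extends to $P$ with norm at most $\|u\|/\eta$. The space $X^{**}$ has cotype $q$. It therefore does not contain $\ell_\infty$, and is not injective \cite{Ro}.

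It remains to show that $\Ext^2(\cdot,X^{**})=0$. By dimension shifting, it suffices to prove that $\Ext^1(W,X^{**})=0$ for every closed subspace $W$ of a space $\ell_1(\Gamma)$. Let $B_W$ be the unit ball of $W$, and let $E$ be the kernel of the canonical surjection $\ell_1(B_W)\to W$. We must extend a given contraction $u:E\to X^{**}$ to $\ell_1(B_W)$.

Consider the finite sets $J\subseteq B_W$ whose absolutely convex hull contains half the unit ball of their span. Every finite subset of $B_W$ lies in such a $J$. Put $E_J=E\cap\ell_1(J)$. Then $\ell_1(J)/E_J$ is $2$-isomorphic to a subspace of $\ell_1$, so $E_J\subseteq\ell_1(J)$ is admissible. The union of the $E_J$ is dense in $E$: truncate an element of $E$, and cancel its small image in $W$ by changing one more coordinate.

For each such $J$ and each finite $\Sigma\subseteq X^*$, local reflexivity gives an operator $E_J\to X$ of norm at most $2$ that agrees with $u$ when tested against $\Sigma$. Extend it to $\ell_1(J)$ with norm at most $2/\eta$, and compose with the coordinate projection from $\ell_1(B_W)$. Any pointwise weak$^*$ cluster point of the resulting net extends $u$.
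\end{proof}

\section{Higher self-extensions of Hilbert space}\label{sec:ext}

As in \cite{Ext2}, we splice twisted Hilbert spaces. We use one for each factor of a tensor power, and detect the resulting class on a chain whose boundary is small compared with its size.

\begin{proof}[Proof of Theorem E]
For $l\geq1$ let $N=2^l$, $H=\ell_2^N$ and $Z=Z^N(\R)$. Let $H_n$ be the $n$-th Hilbertian tensor power of $H$. Singling out the $k$-th factor identifies $H_n$ with $\ell_2^N(H_{n-1})$, so Lemma~\ref{lem:kp} gives an exact sequence $0\to H_n\to Z_k\to H_n\to0$ with $Z_k=Z^N(H_{n-1})$. Since $\Omega(x\otimes h)=\Omega x\otimes h$, the natural multilinear map $H^{k-1}\times Z\times H^{n-k}\to Z_k$ is contractive. Splicing gives
\begin{equation}\label{eq:splice}
0\to H_n\to Z_n\to\cdots\to Z_1\to H_n\to0.
\end{equation}
The $\ell_2$-sum over $l$ of these sequences is exact, by Lemma~\ref{lem:kp}. We show that its class $\xi\in\Ext^n(\ell_2,\ell_2)$ is nonzero.

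For $0\leq k\leq l$, let $U_k$ be the set of vectors in $H$ whose support is a dyadic interval of length $2^k$ and whose nonzero entries are $\pm2^{-k/2}$. For $u\in U_k$ we have $\Omega u=k\beta u$, where $\beta=\log\sqrt2$. If $k\geq1$, halving the support gives $u=(u'+u'')/\sqrt2$ with $u',u''\in U_{k-1}$. Let $R_0=\ell_1(U_0\cup\dots\cup U_l)$ and $R_1=\ell_1(U_1\cup\dots\cup U_l)$, with unit vectors $[u]$. Define
\begin{align*}
\partial&:R_1\to R_0,& \partial[u]&=[u]-([u']+[u''])/\sqrt2,\\
a&:R_0\to H,& a[u]&=u,\\
\psi_0&:R_0\to Z,& \psi_0[u]&=(\Omega u,u),\\
\psi_1&:R_1\to H,& \psi_1[u]&=\beta u.
\end{align*}
Then $a\partial=0$, $\pi\psi_0=a$ and $\psi_0\partial=\iota\psi_1$.

Let $w_k$ be the average of $[u]\otimes u$ over $U_k$, and let $w=w_1+\dots+w_l\in R_1\otimes H$. The cross terms $[u']\otimes u''$ and $[u'']\otimes u'$ average to zero, so $\partial w_k=w_k-w_{k-1}$ in $R_0\otimes H$. Write $\langle T,\sum_u[u]\otimes h_u\rangle=\sum_u\langle T[u],h_u\rangle$. In the $H$-valued $\ell_1$-norms we then have
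\begin{equation}\label{eq:folner}
\|w\|=l,\qquad\|\partial w\|\leq2,\qquad\langle\psi_1,w\rangle=\beta l.
\end{equation}

Let $\mathcal R$ be the $n$-th projective tensor power of the complex $R_1\to R_0$, augmented by $a^{\otimes n}$ to $H_n$. It consists of $\ell_1$-spaces, and its differentials have norm at most $3n$. For $k<n$, define $\varphi_k:\mathcal R_k\to Z_{k+1}$ to be
\[
(-1)^{k(k-1)/2}\,\psi_1^{\otimes k}\otimes\psi_0\otimes a^{\otimes(n-k-1)}
\]
on the summand $R_1^{\otimes k}\otimes R_0^{\otimes(n-k)}$, and zero on the other summands. Put $\varphi_n=(-1)^{n(n-1)/2}\psi_1^{\otimes n}:\mathcal R_n\to H_n$. These are contractions, and they form a chain map from $\mathcal R$ to \eqref{eq:splice} over the identity of $H_n$. Indeed, on the distinguished summands this follows from $\psi_0\partial=\iota\psi_1$ and $\pi\psi_0=a$, and on the others from $a\partial=0$.

Take the $\ell_1$-sum of the complexes $\mathcal R$ over $l$. This is a complex of projective spaces. By the comparison theorem, the summed chain map $\varphi$ is homotopic to one that factors through a projective resolution of $\ell_2$. Hence, if $\xi=0$, then $\varphi_n=T\partial$ for a single operator $T$. Pairing with $w^{\otimes n}$ and using \eqref{eq:folner}, we get, for every $l$,
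\[
(\beta l)^n=|\langle\varphi_n,w^{\otimes n}\rangle|=|\langle T,\partial(w^{\otimes n})\rangle|\leq2n\,l^{n-1}\|T\|.
\]
This fails for large $l$.
\end{proof}

\section{Open questions}\label{sec:q}

The constructions in Theorem D do not produce separable or reflexive spaces of finite injective dimension. By Theorem B, the dual of such a space would have cotype $2$ and satisfy Grothendieck's theorem.

\begin{question}
Does every infinite-dimensional separable Banach space have infinite injective dimension? Does every infinite-dimensional reflexive one?
\end{question}

By Proposition~\ref{prop:shift}, every space that is an $L_1$-syzygy of all orders imposes a restriction on the dual spaces of finite injective dimension. It would therefore be useful to have more examples.

\begin{question}
Is $\ell_p$ an $L_1$-syzygy of every order when $1<p<2$? Is every reflexive subspace of $L_1$?
\end{question}

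\end{document}
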